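# A subnormal operator without hyperinvariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every bounded domain $G\subset\mathbb C$ we construct a subnormal operator with spectrum $\overline G$ that has no nontrivial closed hyperinvariant subspace. This answers the hyperinvariant subspace problem for subnormal operators, and hence for hyponormal operators, in the negative. The construction uses Hilbert spaces of discrete Cauchy transforms whose elements are negligible on curves but can cancel the zeros of a holomorphic function.

## 1. Introduction

A Hilbert space operator $S$ is *subnormal* if it is the restriction of a normal operator to a closed invariant subspace. A closed subspace is *hyperinvariant* for $S$ if it is invariant under every bounded operator commuting with $S$. Every nonscalar normal operator has nontrivial hyperinvariant subspaces. In 1978 S. Brown [4] proved that every subnormal operator has a nontrivial invariant subspace. The following question has remained open; see [6, 8, 9] for background.

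> Does every nonscalar subnormal operator have a nontrivial hyperinvariant subspace?

### Previous results

The known positive results include the following.

* Thomson [13] proved that the answer is yes for rationally cyclic subnormal operators.
* Foias, Jung, Ko and Pearcy [8] proved it under conditions on the asymptotics of $(S^{*n}S^n)^{1/n}$ and $(S^nS^{*n})^{1/n}$.
* Gamal' [9] proved it for subnormal contractions whose powers do not tend strongly to zero.
* Guo, Jiang, Wang and Zhu [10] proved that a trace-class perturbation of a subnormal operator $S$ has a nontrivial invariant subspace. They obtained hyperinvariant subspaces when $S$ is normal and its spectrum has positive analytic capacity.

For general operators, OpenAI [12] recently constructed a nonzero quasinilpotent operator without nontrivial hyperinvariant subspaces. Operators without nontrivial invariant subspaces were then constructed in [5]; see also Badea [2]. None of these examples is subnormal. Indeed, a quasinilpotent subnormal operator is zero, and Brown's theorem excludes the others.

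### The new result

**Theorem.** *Let $G\subset\mathbb C$ be a nonempty, bounded, connected open set. There is a subnormal operator $S$ on a separable complex Hilbert space $H$ such that $\sigma(S)=\overline G$ and the only closed hyperinvariant subspaces of $S$ are $\{0\}$ and $H$.*

*More precisely, let $N$ be the minimal normal extension of $S$. Then $\{0\}$ and $H$ are the only closed subspaces of $H$ invariant under the algebra*
$$\mathcal A=\{V|_H:\ V\text{ bounded},\ VN=NV,\ VH\subset H\}.$$

Subnormal operators are hyponormal, so the hyperinvariant subspace problem for hyponormal operators also has a negative answer.

When $G$ is the unit disc, $S$ is a contraction. Thus the hypothesis on the powers in [9] cannot be dropped. The hyperinvariant subspace theorem of [10] also fails to extend from normal to subnormal operators, even for the zero perturbation.

### Method and credits

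The analytic setting resembles that of Abakumov, Baranov and Belov [1]. They study Hilbert spaces of discrete Cauchy transforms $\sum t_a/(z-a)$, with poles spread over the plane and a weighted $\ell^2$ norm on the residues. They derive rigidity of subspaces from the fact that such transforms are controlled outside small exceptional sets.

We prove estimates for transforms with poles on a fine grid (Lemma 1). A transform of small norm is small on any given finite system of curves, yet it can equal $1$ at any prescribed finite set of points. The second property rests on the divergence of $\int|z|^{-2}\,dA$, which is familiar from the work of Brennan [3] and Fernström [7] on point evaluations.

With this lemma we construct spaces $H_\omega\subset L^2(\mu_\omega)$, indexed by the points of a probability space, and a transformation $\tau$ of that space. Every nonzero element of $H_\omega$ can be approximately inverted in $H_{\tau\omega}$ by rational multipliers. The operator $S$ is multiplication by $z$ on the direct integral of the $H_\omega$.

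The device of a direct integral whose commutant contains an operator moving the base is taken from [12]. Selecting finitely many multipliers by compactness, and then making all later parameters small, is in the tradition of the constructions of Enflo and Read. The proof itself uses only classical theorems.

### Notation

We write $\|f\|_\mu$ for the norm in $L^2(\mu)$, $dA$ for area measure, and $D(a,r)$ for an open disc. A *domain* is a nonempty connected open subset of $\mathbb C$. The space $\mathcal O(U)$ of holomorphic functions on $U$ has the topology of locally uniform convergence. "Pole" always means finite pole. A set is *$\eta$-dense in $W$* if every point of $W$ is within distance $\eta$ of it.

A *curve measure* is a finite sum of positive multiples of arc length on smooth Jordan curves. The support of a curve measure $\lambda$ has area zero, and
$$\sup_{\zeta\in\mathbb C}\int|z-\zeta|^{-1/2}\,d\lambda(z)<\infty. \tag{1}$$

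A *regular subdomain* of a bounded domain $D$ is a domain $W$ with three properties:

* $\overline W\subset D$;
* $\partial W$ consists of finitely many disjoint smooth Jordan curves;
* every component of $\widehat{\mathbb C}\setminus\overline W$ meets $\widehat{\mathbb C}\setminus D$.

Every compact subset of $D$ lies in a regular subdomain. To see this, take a smoothly bounded, relatively compact subdomain containing it, and fill in the holes that lie in $D$. By Runge's theorem, a function holomorphic near $\overline W$ is a uniform limit on $\overline W$ of rational functions with no poles in $D$.

For a disc $\Delta$ and an integrable function $f$ on $\partial\Delta$, put
$$Q_\Delta f(z)=\frac1{2\pi i}\int_{\partial\Delta}\frac{f(\zeta)}{z-\zeta}\,d\zeta,\qquad z\notin\overline\Delta .$$
If $f$ is rational with no poles on $\partial\Delta$, then $Q_\Delta f$ is the sum of the principal parts of $f$ at its poles in $\Delta$.

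## 2. Discrete Cauchy transforms on a grid

Let $W$ be a bounded domain with smooth boundary, and let $\lambda$ be a curve measure with support $\Lambda\subset W$. For $\delta>0$ put
$$T(\delta)=\{a\in\delta(\mathbb Z+i\mathbb Z):\ \overline{D(a,\delta)}\subset W\setminus\Lambda\}.$$
For a complex vector $t=(t_a)_{a\in T(\delta)}$ put
$$h_t(z)=\sum_a\frac{t_a}{z-a},\qquad |t|_\delta=\frac1\delta\Big(\sum_a|t_a|^2\Big)^{1/2}.$$

**Lemma 1.**

(i) *There is $C_0>0$, independent of $\delta$ and $t$, such that $\|h_t\|_\lambda\le C_0|t|_\delta$.*

(ii) *Let $d\in\mathbb N$ and $\varepsilon>0$. The following holds for all sufficiently small $\delta$. For every monic polynomial $q$ of degree at most $d$ with all zeros in $\overline W$, there is $t$ with $|t|_\delta\le\varepsilon$ such that all poles of $(1-h_t)/q$ lie in $T(\delta)$.*

*Proof.* (i) Put $\varphi=\frac4{\pi\delta^2}\sum_a t_a1_{D(a,\delta/2)}$. The discs are disjoint, so $\int|\varphi|^2\,dA=\frac4\pi|t|_\delta^2$. For $z\in\Lambda$, the mean value property gives
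$$h_t(z)=\int_W\frac{\varphi(\zeta)}{z-\zeta}\,dA(\zeta).$$
By the Cauchy–Schwarz inequality,
$$|h_t(z)|^2\le\int_W\frac{dA(\zeta)}{|z-\zeta|^{3/2}}\cdot\int_W\frac{|\varphi(\zeta)|^2}{|z-\zeta|^{1/2}}\,dA(\zeta).$$
The first factor is bounded uniformly in $z$. Integrate with respect to $\lambda$ and use (1).

(ii) For a polynomial $s$, let $\|s\|$ be the largest modulus of its coefficients. We claim that, for all sufficiently small $\delta$,
$$\|s\|\le\varepsilon\delta\Big(\sum_{a\in T(\delta)}\Big|\frac{s(a)}{q(a)}\Big|^2\Big)^{1/2} \tag{2}$$
whenever $q$ is monic of degree $k\in\{1,\dots,d\}$, all zeros of $q$ lie in $\overline W\setminus T(\delta)$, and $\deg s<k$.

Suppose not. Then there are $\delta_j\to0$ and such polynomials $q_j,s_j$ with
$$\|s_j\|=1,\qquad \delta_j^2\sum_{a\in T(\delta_j)}|s_j(a)/q_j(a)|^2\le\varepsilon^{-2}.$$
Passing to a subsequence, we may assume that $k$ is fixed, $q_j\to q$ and $s_j\to s\ne0$.

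Let $u_j$ equal $|s_j(a)/q_j(a)|^2$ on the half-open grid square of side $\delta_j$ centred at $a\in T(\delta_j)$, and let it vanish off these squares. Then $u_j\to|s/q|^2$ at every point of $W\setminus\Lambda$ where $q\ne0$. Fatou's lemma gives
$$\int_W|s/q|^2\,dA\le\varepsilon^{-2}.$$
On the other hand, $s/q$ is nonzero and vanishes at infinity, so it has a pole. This pole lies in $\overline W$, and $W$ contains a small open sector with vertex at it. Hence the integral is infinite. This contradiction proves (2).

Now let $q$ be as in (ii). Factors of $q$ with zeros in $T(\delta)$ may be discarded, because poles there are allowed. If $q=1$, take $t=0$. Otherwise let $k=\deg q$, and write $s_{k-1}$ for the coefficient of $z^{k-1}$ in $s$. By (2) and the Riesz representation theorem, there is $t$ with $|t|_\delta\le\varepsilon$ such that
$$\sum_a t_a\frac{s(a)}{q(a)}=-s_{k-1}\qquad(\deg s<k).$$

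Let $w$ be a zero of $q$ of multiplicity $m$, and take $s=q/(z-w)^j$ for $1\le j\le m$. We obtain
$$\sum_a\frac{t_a}{a-w}=-1,\qquad \sum_a\frac{t_a}{(a-w)^j}=0\quad(2\le j\le m).$$
Thus $1-h_t$ vanishes at $w$ to order at least $m$, as required. ∎

## 3. Inverting a compact family of holomorphic functions

We now realize the norm on the residues by a measure on small circles around the poles.

**Proposition 2.** *Let $W$ be a regular subdomain of a bounded domain $D$, and let $U$ be a domain containing $\overline W$. Let $\lambda$ be a curve measure with support $\Lambda\subset W$. Let $\mathcal G\subset\mathcal O(U)\setminus\{0\}$ be compact, and let $\eta>0$. Then there exist*

* *a finite set $T$ and discs $\Delta_a=D(a,\rho)$, $a\in T$, whose closures are pairwise disjoint and lie in $W\setminus\Lambda$,*
* *a curve measure $\alpha$ with support $\bigcup_{a\in T}\partial\Delta_a$,*
* *a finite set $\mathcal P$ of rational functions with no poles in $D\setminus T$,*

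*with the following properties.*

(a) *$\alpha(\mathbb C)\le\eta$, and $\operatorname{supp}\alpha$ is $\eta$-dense in $W$.*

(b) *For every $T'\subset T$ and $f\in L^2(\alpha)$,*
$$\Big\|\sum_{a\in T'}Q_{\Delta_a}f\Big\|_\lambda\le\eta\|f\|_\alpha .$$

(c) *For every $g\in\mathcal G$ there is $p\in\mathcal P$ with $\|pg-1\|_{\lambda+\alpha}<\eta$.*

*Proof.* By compactness and Hurwitz's theorem, there is $d$ such that each $g\in\mathcal G$ has at most $d$ zeros in $\overline W$, counted with multiplicity. Take $C_0$ from Lemma 1 and put $K=2C_0/\eta$. Choose $\varepsilon>0$ with $(C_0+2K)\varepsilon<\eta$.

Fix $\delta$ so small that Lemma 1(ii) holds and $T=T(\delta)$ is $\eta/2$-dense in $W$. For $\rho<\delta/2$, let $\alpha$ be uniform on each circle $\partial\Delta_a$, with mass $(K\rho/\delta)^2$ on each. We show that every sufficiently small $\rho$ works. This is clear for (a).

*Proof of* (b). Let $m_a$ be the root mean square of $|f|$ on $\partial\Delta_a$, so that
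$$\|f\|_\alpha^2=(K\rho/\delta)^2\sum_a m_a^2 .$$
Put $t_a=\frac1{2\pi i}\int_{\partial\Delta_a}f\,d\zeta$ for $a\in T'$, and $t_a=0$ otherwise. Then $|t_a|\le\rho m_a$, so $|t|_\delta\le\|f\|_\alpha/K$. Lemma 1(i) gives
$$\|h_t\|_\lambda\le\tfrac\eta2\|f\|_\alpha .$$
For $z\in\Lambda$ and $\zeta\in\partial\Delta_a$ we have $|(z-\zeta)^{-1}-(z-a)^{-1}|\le2\rho/\delta^2$. Hence, on $\Lambda$,
$$\Big|\sum_{a\in T'}Q_{\Delta_a}f-h_t\Big|\le\frac{2\rho^2}{\delta^2}\sum_a m_a\le\frac{2\rho\sqrt{\#T}}{K\delta}\,\|f\|_\alpha .$$
This proves (b) for small $\rho$, uniformly in $T'$ and $f$.

*Proof of* (c). As $\rho\to0$ with $\delta$ fixed,
$$\rho\,h_t(a+\rho e^{i\vartheta})=t_ae^{-i\vartheta}+O(\rho|t|_\delta),$$
uniformly in $a$, $\vartheta$ and $t$. So for small $\rho$,
$$\|h_t\|_\alpha\le2K|t|_\delta\quad\text{for all }t. \tag{3}$$
Fix $\rho$ such that (a), (b) and (3) hold.

Let $g\in\mathcal G$. Write $g=qu$, where $q$ is monic of degree at most $d$ with zeros in $\overline W$, and $u$ is holomorphic and zero-free near $\overline W$. Take $t$ from Lemma 1(ii). Choose rational functions $R_j$ without poles in $D$ that converge to $1/u$ uniformly on $\overline W$.

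The functions $p_j=R_j(1-h_t)/q$ have no poles in $D\setminus T$. Moreover, $p_jg-1\to-h_t$ uniformly on the support of $\lambda+\alpha$, and
$$\|h_t\|_{\lambda+\alpha}\le(C_0+2K)\varepsilon<\eta .$$
Therefore some $p=p_j$ satisfies $\|pg-1\|_{\lambda+\alpha}<\eta$. For fixed $p$, this is an open condition on $g$. By compactness, finitely many $p$ suffice. ∎

## 4. Construction of the measures

Fix the domain $G$ of the Theorem. Let $\lambda_0$ be arc length on a circle $\Lambda_0\subset G$.

At stage $n\ge1$ we construct a finite set $T_n$, a finite set $\mathcal P_n$ of rational functions, and curve measures $\nu_{n,k}$ for $-n\le k\le n$. We write
$$G_n=G\setminus\bigcup_{m<n}T_m,\qquad \lambda_n=\lambda_0+\sum_{m=1}^n\nu_{m,-m},\qquad \Lambda_n=\operatorname{supp}\lambda_n .$$
Each $G_n$ is a domain. The induction hypothesis at the start of stage $n$ is that $\Lambda_{n-1}\subset G_n$, and that the functions in $\bigcup_{m<n}\mathcal P_m$ have no poles in $G_n$.

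**Step 1. Domains and small parameters.** Choose regular subdomains $W_n,U_n$ of $G_n$ such that
$$\Lambda_{n-1}\subset W_n,\qquad \overline{W_n}\subset U_n,$$
and $W_n$ is $1/n$-dense in $G$. Let $B_n\ge1$ be a bound for $|p|$ on $\overline{U_n}$, valid for all $p\in\bigcup_{m<n}\mathcal P_m$. Put
$$d_n=\min\{1,\operatorname{dist}(\overline{U_n},\mathbb C\setminus G_n)\},\qquad \theta_n=100^{-n}B_n^{-2}d_n^{\,n},\qquad \eta_n=\theta_n^{\,n+2}. \tag{4}$$

**Step 2. A compact family.** Let $\beta_n'$ be arc length on $\partial U_n$, scaled to have total mass $\eta_n$. For $f\in L^2(\beta_n')$ put
$$\mathcal C_nf(z)=\frac1{2\pi i}\int_{\partial U_n}\frac{f(\zeta)}{\zeta-z}\,d\zeta,\qquad z\in U_n .$$
Let $\mathcal G_n$ be the closure in $\mathcal O(U_n)$ of
$$\{\mathcal C_nf:\ \|f\|_{\beta_n'}\le1,\ \ \|\mathcal C_nf\|_{\lambda_{n-1}}\ge\tfrac14\}.$$
This set is compact by Montel's theorem. It does not contain $0$, because $\Lambda_{n-1}$ is a compact subset of $U_n$.

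**Step 3. New poles and multipliers.** Apply Proposition 2 with
$$(D,W,U,\lambda,\mathcal G,\eta)=(G_n,W_n,U_n,\lambda_{n-1},\mathcal G_n,\eta_n).$$
We obtain $T_n$, discs $\Delta_a=D(a,\rho_n)$ for $a\in T_n$, a measure $\alpha_n$, and a finite set $\mathcal P_n$. Put
$$\kappa_n=\lambda_{n-1}+\alpha_n .$$
Let $A_n\ge1$ be a bound for $|p|$ on $\operatorname{supp}\kappa_n$, valid for all $p\in\mathcal P_n$.

**Step 4. Smaller circles that suppress the new poles.** For $r_n<\rho_n/2$, put $\Delta_a'=D(a,r_n)$, $a\in T_n$. Let $\beta_n''$ be arc length on $\bigcup_{a\in T_n}\partial\Delta_a'$, scaled to have total mass $\eta_n$.

These circles are at distance at least $\rho_n/2$ from $\operatorname{supp}\kappa_n$. Hence, on $\operatorname{supp}\kappa_n$,
$$\Big|\sum_{a\in T_n}Q_{\Delta_a'}f\Big|\le\frac{2r_n\,\#T_n}{\rho_n\sqrt{\eta_n}}\,\|f\|_{\beta_n''}.$$
Fix $r_n$ so small that
$$\Big\|\sum_{a\in T_n}Q_{\Delta_a'}f\Big\|_{\kappa_n}\le\frac{10^{-n}}{A_n}\|f\|_{\beta_n''}\qquad(f\in L^2(\beta_n'')). \tag{5}$$

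**Step 5. Weights.** Put $\beta_n=\beta_n'+\beta_n''$. Choose $\gamma_n\in(0,1]$ such that
$$\gamma_n|p|^2\le1\ \text{ on }\operatorname{supp}\beta_n\qquad(p\in\mathcal P_n). \tag{6}$$
Define
$$\nu_{n,k}=\begin{cases}\theta_n^k(\alpha_n+\beta_n),&-n\le k\le0,\\[2pt] \theta_n^k(\alpha_n+\gamma_n\beta_n),&1\le k\le n.\end{cases}$$

We have $\Lambda_n\subset\overline{U_n}\setminus T_n\subset G_{n+1}$, and the functions in $\mathcal P_n$ have no poles in $G_{n+1}$. So the induction continues.

### Properties of the measures

For fixed $n$, the measures $\nu_{n,k}$ are bounded by constant multiples of one another. Their common support lies in $\overline{U_n}$ and is disjoint from $\Lambda_{n-1}$. Since $3\theta_n^{-n}\eta_n\le\theta_n$, we have
$$\nu_{n,k}(\mathbb C)\le\theta_n\quad(|k|\le n),\qquad \nu_{n,k+1}\le\theta_n\nu_{n,k}\quad(-n\le k<n). \tag{7}$$

Since $\nu_{n,k}\ge\theta_n^n\alpha_n$, Proposition 2(b) gives
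$$\Big\|\sum_{a\in T'}Q_{\Delta_a}f\Big\|_{\lambda_{n-1}}\le\theta_n\|f\|_{\nu_{n,k}}\qquad(T'\subset T_n,\ |k|\le n). \tag{8}$$

Since $\alpha_n\le\nu_{n,-n}$ and $\Lambda_{m-1}\subset U_m$, we also have
$$\kappa_n\le\lambda_{m-1},\qquad A_n\le B_m\qquad(m>n). \tag{9}$$

Put
$$T=\bigcup_nT_n,\qquad \mathcal P=\bigcup_n\mathcal P_n,\qquad \lambda_\infty=\lambda_0+\sum_{n\ge1}\nu_{n,-n}.$$
The measure $\lambda_\infty$ is finite. Its closed support is $\overline G$, by Step 1 and Proposition 2(a). No $\Lambda_n$ meets $T$, because $\Lambda_n\subset\Lambda_m\subset G_{m+1}$ for all $m\ge n$.

Let $\mathcal R$ be the algebra of rational functions with no poles in $G\setminus T$. It contains the polynomials and $\mathcal P$.

Each $f\in\mathcal R$ is bounded on each $\Lambda_n$. For large $m$, it has no poles in $G_m$. Hence $|f|\le Cd_m^{-\ell}$ on $\overline{U_m}$, where $C$ and $\ell$ depend only on $f$. By (4),
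$$\theta_m\max_{\overline{U_m}}|f|^2\le C^2\,100^{-m}\quad\text{for all large }m. \tag{10}$$
Together with (7), this shows that $\mathcal R\subset L^2(\lambda_\infty)$.

## 5. Approximate inversion of every nonzero vector

Identify $\{-n,\dots,n\}$ with the cyclic group $\mathbb Z/(2n+1)\mathbb Z$, and put
$$\Omega=\prod_{n\ge1}\{-n,\dots,n\},\qquad \tau\omega=\omega+(1,1,1,\dots).$$
For $\omega\in\Omega$ define
$$\mu_\omega=\lambda_0+\sum_{n\ge1}\nu_{n,\omega_n}.$$
Each $\mu_\omega$ is dominated by $\lambda_\infty$ and has the same null sets as $\lambda_\infty$. Let $H_\omega$ be the closure of $\mathcal R$ in $L^2(\mu_\omega)$.

Call $\omega$ *good* if $\omega_n=n$ for only finitely many $n$, and $\omega_n=0$ for infinitely many $n$.

**Proposition 3.** *Let $\omega$ be good.*

(i) *For every $p\in\mathcal R$ there is a constant $C$ such that $|p|^2\mu_{\tau\omega}\le C\mu_\omega$.*

(ii) *For every nonzero $f\in H_\omega$,*
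$$\inf_{p\in\mathcal P}\|pf-1\|_{\mu_{\tau\omega}}=0 .$$

*Proof.* Choose $n_0$ such that $\omega_m<m$ for all $m\ge n_0$.

(i) By (7) and (10), we have $|p|^2\nu_{m,\omega_m+1}\le\nu_{m,\omega_m}$ for all large $m$. For the finitely many remaining terms, $p$ is bounded on the support and the two measures are comparable.

(ii) Fix $n\ge n_0$ with $\omega_n=0$. We first prove the following.

**Claim.** *If $f\in\mathcal R$, $\|f\|_{\mu_\omega}\le1$ and $\|f\|_{\lambda_{n-1}}\ge\frac12$, then*
$$\min_{p\in\mathcal P_n}\|pf-1\|_{\mu_{\tau\omega}}\le6\cdot10^{-n}. \tag{11}$$

Since $\omega_n=0$, we have $\mu_\omega\ge\nu_{n,0}\ge\beta_n$. Therefore $\|f\|_{\beta_n'}\le1$ and $\|f\|_{\beta_n''}\le1$. Put $g=\mathcal C_nf$. By the residue theorem, $f-g$ equals, on $U_n$, the sum of the principal parts of $f$ at its poles in $U_n$. These poles belong to $\bigcup_{m\ge n}T_m$.

*Grouping the poles.* Consider the following discs:

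* the discs $\Delta_a'$ with $a\in T_n$, which we assign to generation $n$;
* for each $m>n$, the discs $\Delta_a$ with $a\in T_m\cap U_n$, which we assign to generation $m$.

The closure of a disc of generation $m>n$ misses $\Lambda_{m-1}$. That set contains $\partial U_n$, $\operatorname{supp}\kappa_n$, and the boundaries of all discs of earlier generations. It follows that all our discs lie in $U_n$ and have closures disjoint from $\operatorname{supp}\kappa_n$. It also follows that a disc is either contained in, or disjoint from, each disc of an earlier generation. Discs of the same generation are disjoint.

Keep only those discs that are not contained in a disc of an earlier generation in this family. The discs kept are pairwise disjoint and cover all poles of $f$ in $U_n$. Hence there are subsets $T_m'\subset T_m$ such that, on $\operatorname{supp}\kappa_n$,
$$f-g=\sum_{a\in T_n}Q_{\Delta_a'}f+\sum_{m>n}\ \sum_{a\in T_m'}Q_{\Delta_a}f .$$
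Only finitely many terms are nonzero.

Apply (5) to the first sum, and apply (8) with $k=\omega_m$ to the others. Using (9) and (4), we get
$$\|f-g\|_{\kappa_n}\le\frac{10^{-n}}{A_n}+\sum_{m>n}\theta_m\le\frac{2\cdot10^{-n}}{A_n}. \tag{12}$$

*Choosing the multiplier.* By (12), $\|g\|_{\lambda_{n-1}}\ge\frac12-\frac15>\frac14$, so $g\in\mathcal G_n$. Proposition 2(c) gives $p\in\mathcal P_n$ with $\|pg-1\|_{\kappa_n}<\eta_n$. Since $|p|\le A_n$ on $\operatorname{supp}\kappa_n$, (12) yields
$$\|pf-1\|_{\kappa_n}\le3\cdot10^{-n}. \tag{13}$$

*The rest of the measure.* Since $(\tau\omega)_n=1$, we have $\mu_{\tau\omega}\le\kappa_n+\chi$, where
$$\chi=\theta_n\gamma_n\beta_n+\sum_{m>n}\nu_{m,\omega_m+1}.$$
By (6), (7) and (4),
$$|p|^2\chi\le\theta_n\beta_n+\sum_{m>n}B_m^2\theta_m\nu_{m,\omega_m}\le100^{-n}\mu_\omega ,$$
and
$$\chi(\mathbb C)\le\sum_{m\ge n}\theta_m\le2\cdot100^{-n}.$$
Therefore $\|pf-1\|_\chi\le\|pf\|_\chi+\|1\|_\chi\le3\cdot10^{-n}$. Together with (13), this proves the Claim.

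Now let $f\in H_\omega$ with $\|f\|_{\mu_\omega}=1$. The measure $\lambda_0+\sum_{m<n}\nu_{m,\omega_m}$ is dominated by both $\lambda_{n-1}$ and $\mu_\omega$. For all large $n$, the norm of $f$ with respect to it exceeds $\frac12$. Fix such an $n\ge n_0$ with $\omega_n=0$.

Choose $f_j\in\mathcal R$ with $\|f_j\|_{\mu_\omega}\le1$ and $f_j\to f$ in $L^2(\mu_\omega)$. The Claim applies to $f_j$ for large $j$. Since $\mathcal P_n$ is finite, part (i) lets us pass to the limit, so (11) holds for $f$. There are arbitrarily large such $n$. Hence $\inf_{p\in\mathcal P}\|pf-1\|_{\mu_{\tau\omega}}=0$ for unit vectors $f$.

To cover vectors of arbitrary norm, we **enlarge $\mathcal P$, here and in statement (ii), to the set of all rational scalar multiples of its elements**. It remains a countable subset of $\mathcal R$. If $f\ne0$, apply the preceding paragraph to $f/\|f\|_{\mu_\omega}$, and approximate the scalar $1/\|f\|_{\mu_\omega}$ by rational numbers. This proves (ii). ∎

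## 6. Proof of the Theorem

### A probability measure on $\Omega$

We need almost every $\omega$ to be good, and we need $\tau$ to preserve null sets. Define probabilities on $\{-n,\dots,n\}$ by
$$\mathbb P_n(k)=c_n(n+1-|k|)^2,$$
where $c_n$ is the normalizing constant. Note that $c_n\le3/n^3$. Let $\mathbb P=\prod_n\mathbb P_n$.

We have $\mathbb P_n(n)=c_n$ and $\mathbb P_n(0)\ge1/(2n+1)$. By the two Borel–Cantelli lemmas, $\mathbb P$-almost every $\omega$ is good.

We use Kakutani's theorem [11] in the following form. Let $\mathbb P_n,\mathbb P_n'$ be strictly positive probabilities on finite sets, with
$$\sum_n\sum_k\Big(\sqrt{\mathbb P_n(k)}-\sqrt{\mathbb P_n'(k)}\Big)^2<\infty .$$
Then $\prod\mathbb P_n$ and $\prod\mathbb P_n'$ have the same null sets.

Take $\mathbb P_n'(k)=\mathbb P_n(k+1)$, with cyclic addition. The inner sum equals $2nc_n\le6/n^2$. Hence the measure $E\mapsto\mathbb P(\tau E)$ has the same null sets as $\mathbb P$.

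Let $\Sigma$ be the countable group of translations of $\Omega$ that change only finitely many coordinates. For $\phi\in\Sigma\cup\{\tau\}$, let $J_\phi$ be a finite Borel density such that
$$\mathbb P(\phi E)=\int_EJ_\phi\,d\mathbb P .$$
For $\phi\in\Sigma$, we may take $J_\phi$ bounded.

### The operator

The density $d\mu_\omega/d\lambda_\infty$ is a Borel function of $(\omega,z)$. So
$$d\mathbf m(\omega,z)=d\mu_\omega(z)\,d\mathbb P(\omega)$$
defines a finite Borel measure on $\Omega\times\overline G$. Let $N$ be multiplication by $z$ on the separable space $L^2(\mathbf m)$. Put
$$H=\overline{\operatorname{span}}\,\{1_Y(\omega)f(z):\ Y\subset\Omega\text{ Borel},\ f\in\mathcal R\},\qquad S=N|_H .$$
Then $S$ is subnormal.

If $F\in H$, then $F_\omega:=F(\omega,\cdot)$ belongs to $H_\omega$ for almost every $\omega$. Indeed, a sequence in the span that converges to $F$ has a subsequence converging in $L^2(\mu_\omega)$ for almost every $\omega$.

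The functions $1_Y(\omega)z^j\bar z^k$ span a dense subspace of $L^2(\mathbf m)$, so $N$ is the minimal normal extension of $S$. Halmos's spectral inclusion theorem (see [6]) states that then $\sigma(N)\subset\sigma(S)$. Here $\sigma(N)=\operatorname{supp}\lambda_\infty=\overline G$.

If $w\notin\overline G$, then $(z-w)^{-1}$ belongs to $\mathcal R$ and is bounded on $\overline G$. Multiplication by it inverts $S-w$. Thus $\sigma(S)=\overline G$.

### Operators in the commutant

Let $\phi\in\Sigma\cup\{\tau\}$, let $p\in\mathcal R$, and let $E\subset\Omega$ be Borel. Call the triple $(\phi,p,E)$ *admissible* if, for some constant $C$,
$$J_\phi(\omega)\le C\quad\text{and}\quad|p|^2\mu_{\phi\omega}\le C\mu_\omega\qquad(\omega\in E). \tag{14}$$
For fixed $\phi$, $p$ and $C$, these inequalities define a Borel set of $\omega$. Indeed, different stages have disjoint supports, so the second inequality is a countable family of conditions on single coordinates.

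For an admissible triple, define $V=V_{\phi,p,E}$ by
$$(VF)(\phi\omega,z)=1_E(\omega)\,p(z)\,F(\omega,z).$$
Then
$$\|VF\|_{\mathbf m}^2=\int_E\|pF_\omega\|_{\mu_{\phi\omega}}^2\,J_\phi(\omega)\,d\mathbb P(\omega)\le C^2\|F\|_{\mathbf m}^2 .$$
So $V$ is a well-defined bounded operator on $L^2(\mathbf m)$. It commutes with $N$. It maps $1_Yf$ to $1_{\phi(Y\cap E)}\,pf$, so it leaves $H$ invariant. Hence $V|_H\in\mathcal A$.

If $\phi\in\Sigma$, then $(\phi,1,E)$ is admissible for every Borel set $E$. This is because $\phi$ changes only finitely many coordinates, and the measures $\nu_{n,k}$ with fixed $n$ are comparable.

### The algebra $\mathcal A$ has no nontrivial invariant subspace

Let $M\subset H$ be a nonzero closed $\mathcal A$-invariant subspace. We regard indicators of subsets of $\Omega$ as elements of $H$.

**First, $M$ contains the indicator of a set of positive measure.** Take $0\ne F\in M$. There is a Borel set $E$ with $\mathbb P(E)>0$ such that every $\omega\in E$ is good and satisfies $0\ne F_\omega\in H_\omega$.

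Let $\varepsilon>0$. By Proposition 3, for each $\omega\in E$ there is a pair $(p,C)\in\mathcal P\times\mathbb N$ such that the inequalities in (14) hold at $\omega$ with $\phi=\tau$, and
$$\|pF_\omega-1\|_{\mu_{\tau\omega}}<\varepsilon .$$
There are countably many pairs, and for each pair these conditions define a Borel set. We can therefore partition $E$ into Borel sets $E_j$, with multipliers $p_j\in\mathcal P$, such that $(\tau,p_j,E_j)$ is admissible and the last inequality holds on $E_j$ with $p=p_j$.

The vectors $F_j=V_{\tau,p_j,E_j}F$ belong to $M$. They are supported on the disjoint sets $\tau E_j\times\overline G$, and
$$\|F_j-1_{\tau E_j}\|_{\mathbf m}^2\le\varepsilon^2\,\mathbb P(\tau E_j).$$
Consequently
$$\limsup_{\ell\to\infty}\Big\|\sum_{j\le\ell}F_j-1_{\tau E}\Big\|_{\mathbf m}\le\varepsilon .$$
Since $\varepsilon$ is arbitrary, $1_{\tau E}\in M$. Also $\mathbb P(\tau E)>0$.

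**Second, $M$ contains the constant function $1$.** Apply the operators $V_{\phi,1,Y}$ with $\phi\in\Sigma$ to $1_{\tau E}$. This shows that $M$ contains the indicator of every Borel subset of $\phi(\tau E)$.

The set $\bigcup_{\phi\in\Sigma}\phi(\tau E)$ is a tail event of positive probability. By Kolmogorov's zero–one law, it has probability one. Writing it as a countable disjoint union of Borel subsets of the sets $\phi(\tau E)$, we get $1\in M$.

**Third, $M=H$.** Let $p\in\mathcal R$, and let $Y\subset\Omega$ be Borel. By Proposition 3(i), up to a null set, $\tau^{-1}Y$ is a countable disjoint union of Borel sets $Y_j$ for which $(\tau,p,Y_j)$ is admissible. Then
$$1_{\tau Y_j}\,p=V_{\tau,p,Y_j}1\in M .$$
Since $\tau$ preserves null sets, the sum of these functions converges in $L^2(\mathbf m)$ to $1_Y\,p$. Thus $M$ contains all the functions that span $H$, and $M=H$.

Every element of $\mathcal A$ commutes with $S$, so every hyperinvariant subspace of $S$ is $\mathcal A$-invariant. The Theorem follows. ∎
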